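\documentclass[final]{siamltex}

\usepackage{amssymb}
\usepackage[leqno]{amsmath}
\usepackage{enumerate}

\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\A}{\mathbb{A}}
\newcommand{\dd}{\,{\rm d}}
\newtheorem{remark}[theorem]{Remark}

\title{The Osgood Condition and Non-uniqueness for the Unforced
Two-Dimensional Semi-Geostrophic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Weak solutions of the two-dimensional periodic semi-geostrophic equations in dual variables are shown to be non-unique, with no external force. The initial density is a steady state which is bounded below, is smooth away from one point, and belongs to $L^p$ for every finite $p$. More precisely, a modulus of continuity of the geostrophic velocity guarantees weak-strong uniqueness if and only if it satisfies the Osgood condition. The steady state consists of infinitely many nested unstable rings, each of which excites the next larger one by resonance. The proof rests on a multilevel decomposition of the perturbation and on the double divergence form of the Hessian determinant. It uses no regularity theory for the Monge-Amp\`ere equation.
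\end{abstract}

\begin{keywords}
semi-geostrophic equations, Monge-Amp\`ere equation, non-uniqueness, Osgood condition, multilevel decomposition
\end{keywords}

\section{Introduction}
We consider the uniqueness problem for the semi-geostrophic equations, a model of large scale atmospheric flows (cf.~\cite{Hoskins}). In dual variables on the torus $\T=\R^2/\mathbb Z^2$ they read
\begin{equation}\label{SG}
\partial_t\rho+\div(\rho U)=0,\qquad U=J(y-\nabla P),\qquad \det D^2P=\rho .
\end{equation}
Here $\rho$ is a probability density, $P$ is convex, $P-|y|^2/2$ is periodic, and $J$ is the counterclockwise rotation by $\pi/2$.

Global weak solutions with $L^p$ densities were constructed by Benamou and Brenier~\cite{BB}; see also~\cite{LL,Loeper}. They give rise to Lagrangian solutions in physical space~\cite{CF}, and to Eulerian ones when the density is bounded above and below~\cite{ACDF}. Much less is known about uniqueness (cf.~\cite{Figalli}). It is proved in~\cite{Loeper} for H\"older continuous densities. Weak-strong uniqueness is proved in~\cite{FT} under a uniform convexity assumption, which makes $\nabla P$ Lipschitz. For the closely related planar Euler equations, Vishik~\cite{Vishik} obtained non-uniqueness with $L^p$ vorticity from an unstable vortex; see also~\cite{ABC,CFMS}. That construction needs an external force, which sustains a self-similar background flow.

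We shall show that weak solutions of the unforced system \eqref{SG} are not unique, and we shall identify the moduli of continuity which rule this out. Let $\omega$ be a concave modulus of continuity. If the Osgood condition
\begin{equation}\label{osgood}
\int_0^1\frac{{\rm d}r}{\omega(r)}=\infty
\end{equation}
holds, a solution whose velocity has modulus $\omega$ is unique among all weak solutions (Theorem~\ref{thm:unique}). If \eqref{osgood} fails, there is a steady state $\bar\rho$ whose velocity has modulus $C\omega$, with
\[
\frac12\le\bar\rho(y)\le 2\Big(\frac{\omega(|y|)}{|y|}\Big)^2,
\]
which is also the initial value of an unsteady weak solution (Theorem~\ref{thm:main}). The unsteady solution is transported by a measure preserving flow. In particular, non-uniqueness occurs for a density such that $\exp(\bar\rho^{\,b})$ is integrable for every $b<1/2$. The case of densities bounded both above and below is not settled here.

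The key to the construction is a chain of nested, linearly unstable rings. The density increases by a fixed factor from one ring to the next smaller one. Hence the growth rates tend to infinity, and a disturbance can travel from the origin to the outermost ring in finite time. The difficulty is that we lose control of a ring once it leaves the linear regime, and its later motion might cancel the signal that it has sent outward. We therefore choose consecutive rings with nearly equal eigenvalues. The signal emitted during the linear phase then accumulates by resonance and outweighs everything that is emitted afterwards. The interaction is carried by second moments. Since the Hessian determinant is the double divergence of an expression quadratic in the gradient, all nonlinear contributions to these moments are bounded by a single Dirichlet integral.

The idea that an error can climb from infinitely small scales in finite time goes back to Lorenz~\cite{Lorenz}. An inverse cascade of a different kind gives non-uniqueness for the Navier-Stokes equations in~\cite{CP}, and infinitely many layers of separated scales are used for blow-up in~\cite{CMZ}. Our ring is a modification of the shielded vortex of~\cite{Flierl}. As in~\cite{CFMS}, it is obtained by smoothing a piecewise constant profile. The combination of a linear estimate in a weak norm with a transport estimate in a stronger one is taken from the theory of nonlinear instability~\cite{BGS,Lin}.

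The paper has the following plan. Weak solutions are recalled in Section~2, where the sufficiency of \eqref{osgood} is also proved. The unstable ring is constructed in Section~3. In Section~4 we define the steady state and estimate the interaction between its levels. The cascade and the non-uniqueness theorem are established in Section~5.

\section{Weak Solutions of the Semi-Geostrophic Equations}
We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, also for complex functions. On $\T$, $|y|$ denotes the distance to the origin.

\subsection{Existence and Compactness}
For every probability density $\rho$ on $\T$ there is a convex function $P$ on $\R^2$, unique up to a constant, such that $P-|y|^2/2$ is periodic and $\det D^2P=\rho$ in the sense of Alexandrov. The map $\nabla P$ pushes $\rho\dd y$ forward to the Lebesgue measure on $\T$, and $|\nabla P-y|\le1$ (cf.~\cite{Cordero,ACDF}). By uniqueness and the compactness of convex functions, weak convergence of the densities implies almost everywhere convergence of $\nabla P$.

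A \emph{weak solution} is a weakly continuous curve of probability densities which satisfies the first equation of \eqref{SG} in distributions. Its velocity $U$ is bounded and divergence free, and is bounded in $BV$ because $P$ is convex. We use two results on such fields.
\begin{enumerate}[(a)]
\item $U$ has a measure preserving flow $X_t$. Bounded solutions of $\partial_tg+\div(gU)=0$ are unique and renormalized, and $g(t,X_t)=g(0,\cdot)$; see~\cite{Ambrosio}.
\item For every weak solution there is a probability measure on the integral curves $\gamma$ of $U$ under which $\gamma(t)$ has law $\rho(t)\dd y$; see~\cite[Theorem~8.2.1]{AGS}.
\end{enumerate}
A function is called even if it is invariant under $y\mapsto-y$.

\begin{lemma}\label{lem:exist}
Every bounded even probability density is the initial value of a bounded even weak solution on $[0,\infty)$. Let $\rho^N$ be bounded weak solutions with $\rho^N(0)\to\rho_0$ in $L^2$. Then a subsequence converges weakly in $L^2$, locally uniformly in time, to a weak solution $\rho$ with $\rho(t,X_t)=\rho_0$.
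\end{lemma}
\begin{proof}
We start with the second statement. By (a), $\rho^N$ is bounded in $L^\infty_tL^2$ and Lipschitz in time with values in $H^{-1}$. So a subsequence converges as stated. The velocities converge boundedly almost everywhere, and the limit is a weak solution. For each $M$, weak limits of $\min(\rho^N,M)$ are bounded solutions of the limit transport equation. By (a) they equal $\min(\rho_0,M)\circ X_t^{-1}$. Since $\|(\rho^N-M)_+\|_{L^1}\lesssim1/M$, we get $\rho(t,X_t)=\rho_0$.

For the first statement we follow~\cite{BB}. On each interval $[nh,(n+1)h]$, transport the density by the velocity at time $nh$, mollified at scale $h$ with an even kernel. This preserves the bounds and the evenness. The compactness argument above applies as $h\to0$.
\end{proof}

\subsection{Uniqueness under the Osgood Condition}
A \emph{modulus} is a continuous concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(r)\ge r$. The last requirement is a normalization, because adding $r$ to $\omega$ does not affect \eqref{osgood}. The next proof adapts the stability estimate for optimal maps which is attributed to Ambrosio in~\cite{Gigli}. For the Lipschitz case compare~\cite{FT}.

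\begin{theorem}[Uniqueness]\label{thm:unique}
Let $\omega$ satisfy \eqref{osgood}. Let $\bar\rho$ be a weak solution on $[0,T]$ with $|\nabla\bar P(t,y)-\nabla\bar P(t,y')|\le\omega(|y-y'|)$. Then every weak solution $\rho$ with $\rho(0)=\bar\rho(0)$ equals $\bar\rho$ on $[0,T]$.
\end{theorem}
\begin{proof}
Let $\gamma$ be the random curve given by (b) for $\rho$, lifted to $\R^2$. Let $\bar\gamma$ be the integral curve of $\bar U$ with the same initial point. It is unique by \eqref{osgood}, so by (b) the law of $\bar\gamma(t)$ is $\bar\rho(t)\dd y$. Put
\[
\xi=\gamma-\bar\gamma,\qquad x=\nabla P(\gamma),\qquad \bar x=\nabla\bar P(\bar\gamma).
\]
With $P^*$ the Legendre transform, set $H(y,x)=P(y)+P^*(x)-x\cdot y\ge0$, and define $\bar H$ from $\bar P$ in the same way. The difference $\bar H-H$ is the sum of a periodic function of $y$ and a periodic function of $x$. Both $x$ and $\bar x$ are uniformly distributed on $\T$, and $H(\gamma,x)=0$. Hence
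\[
\mathbb E\,\bar H(\gamma,x)=\mathbb E\,(\bar H-H)(\gamma,\bar x)\le\mathbb E\,\bar H(\gamma,\bar x)\le\mathbb E\,|\xi|\omega(|\xi|).
\]
The definition of $\bar P^*$ gives, for every $z\in\R^2$,
\[
(x-\nabla\bar P(\gamma))\cdot z\le\bar H(\gamma,x)+|z|\omega(|z|).
\]
We take $z=J\xi$ and use $\xi\cdot\dot\xi=J\xi\cdot(x-\bar x)$. For $e^2=\mathbb E|\xi|^2$ this yields
\[
\frac12\frac{\rm d}{{\rm d}t}e^2\le3\,\mathbb E\,|\xi|\omega(|\xi|)\le6e\,\omega(e),
\]
where we used $\omega(r)\le(1+r/e)\omega(e)$. Thus $e=0$ by \eqref{osgood}.
\end{proof}

\section{An Unstable Ring}
In this section we work in $\R^2$, with variable $z$ and polar coordinates $(r,\theta)$.

\subsection{The Linearized Operator}
Let $0<a<1/9$ and $q\ge1$. A \emph{ring} is a smooth radial function $\rho_*$ such that
\[
\tfrac12\le\rho_*\le2,\qquad \rho_*=q^2\ \text{ for } r\le3a,\qquad \rho_*=1\ \text{ for } r\ge\tfrac13,\qquad \int(\rho_*-1)\dd z=0 .
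\]
Its potential is the radial convex function with $P_*'(r)^2=2\int_0^r\rho_*r\dd r$. Put $\Omega=P_*'/r$. The eigenvalues of $D^2P_*$ are $\Omega$ and $P_*''=\rho_*/\Omega$, and both are comparable to one. We have $D^2P_*=qI$ for $r\le3a$ and $D^2P_*=I$ for $r\ge1/3$. Set
\[
\mathcal L=\div(\cof D^2P_*\nabla\,\cdot\,),\qquad \A=\{a<r<1\}.
\]
Let $u$ be compactly supported and even, with zero mean on every circle centered at the origin. We denote by $Gu$ the solution of $\mathcal L\phi=u$ which vanishes at infinity. The operator $G$ is symmetric and gains two derivatives locally.

Let $\mathcal U$ be the space of such $u$ which belong to $H^2$ and are supported in $\overline\A$. For $u\in\mathcal U$ the function $Gu$ is of class $C^2$. It is harmonic outside $\overline\A$ and contains only even angular modes $|m|\ge2$. Consequently
\begin{equation}\label{expansion}
Gu=Q_u+O(r^4\|u\|_{H^2})\quad\text{as } r\to0,\qquad Gu=O(r^{-2}\|u\|_{H^2})\quad\text{as } r\to\infty,
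\end{equation}
with the corresponding bounds for derivatives. Here $Q_u$ is a homogeneous harmonic polynomial of degree two. We fix a smooth radial cutoff $\chi$ with $\chi=0$ for $r\le1/2$ and $\chi=1$ for $r\ge1$. Then $\Delta(\chi Q_u)\in\mathcal U$.

Let $\mathcal X$ be the space of even distributions in $H^{-3}(\R^2)$ which are supported in $\overline\A$. In a frame rotating with unit speed, \eqref{SG} takes the form $\partial_t\rho=J\nabla P\cdot\nabla\rho$. Its linearization at $\rho_*$ is
\[
Lf=\Omega\,\partial_\theta f-r^{-1}\rho_*'\,G\partial_\theta f .
\]
The first term generates a group of differential rotations on $\mathcal X$, of norm $O((1+|t|)^3)$. The second term is a compact operator on $\mathcal X$.

Eigenfunctions with eigenvalue off the imaginary axis are smooth, and they split into angular modes $m\ne0$. Write the eigenvalue as $\lambda=imc$ and put $Gf=\Phi(r)e^{im\theta}$. Then
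\begin{equation}\label{rayleigh}
f=\frac{\rho_*'\Phi}{r(\Omega-c)}e^{im\theta},\qquad
(r\Omega\Phi')'-\frac{m^2P_*''}{r}\Phi=\frac{\rho_*'}{\Omega-c}\Phi .
\end{equation}

\begin{lemma}\label{lem:ring}
There is a ring with $q=1$ for which $L$ has an algebraically simple eigenvalue $\lambda$ in the mode $m=2$ with $\Re\lambda>0$. Apart from this mode and its complex conjugate, every eigenfunction of $L$ in $\mathcal X$ has an eigenvalue of real part at most $\frac12\Re\lambda$.
\end{lemma}
\begin{proof}
Equation \eqref{rayleigh} is invariant under dilations, so the radii can be normalized at the end. By conjugation it suffices to treat even $m\ge2$.

Let $r_1$ be small, $r_2=1$, $r_3=\sqrt3$ and $b=(1-r_1^2)/2$. Let $\nu$ be equal to $1$ on $(r_1,r_2)$, to $-b$ on $(r_2,r_3)$, and to zero elsewhere. Then $\int\nu r\dd r=0$. At the three radii, the jumps of $\nu$ and the values of $h=r^{-2}\int_0^r\nu r\dd r$ are
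\[
(\nu_1,\nu_2,\nu_3)=(1,-1-b,b),\qquad (h_1,h_2,h_3)=(0,b,0).
\]
Mollify $\nu$ at scale $\epsilon$ in the variable $r^2$ with a nonnegative kernel, and call the result $\nu^\epsilon$. Put $\rho_*=1+\epsilon\nu^\epsilon$. As $\epsilon\to0$, we have $(\Omega-1)/\epsilon\to h$ and $P_*''\to1$ uniformly. The derivative $\rho_*'$ is supported in three thin layers and has one sign in each.

\emph{Large $m$.} Let $\Phi$ be an eigenfunction with $\Im c\neq0$, and put
\[
N=\int\big(r\Omega|\Phi'|^2+m^2P_*''|\Phi|^2/r\big)\dd r=-\int\frac{\rho_*'|\Phi|^2}{\Omega-c}\dd r .
\]
On the layers $|\Phi|^2\lesssim N/m$. The flux $\Im(r\Omega\Phi'\overline\Phi)$ has the derivative $\Im c\,\rho_*'|\Phi|^2/|\Omega-c|^2$. It vanishes near $0$ and $\infty$ and is constant between the layers. Averaging over the gaps shows that these constants are $O(N/m)$. Therefore, by the Cauchy-Schwarz inequality,
\[
N^2\le\int|\rho_*'||\Phi|^2\dd r\int\frac{|\rho_*'||\Phi|^2}{|\Omega-c|^2}\dd r\lesssim\frac{\epsilon N}m\cdot\frac N{m|\Im c|}.
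\]
Hence $|\Re\lambda|=m|\Im c|\lesssim\epsilon/m$, with a constant independent of $\epsilon$.

\emph{Fixed $m$.} Let $\Phi$ be the solution of the differential equation in \eqref{rayleigh} which equals $r^m$ near the origin. For large $r$ it is $\mathcal D_m(c)r^m+O(r^{-m})$. The function $\mathcal D_m$ is holomorphic off the real axis, and its zeros give the eigenvalues. Put $c=1+\epsilon\tilde c$ with $|\Im\tilde c|$ bounded below. The coefficient $\rho_*'/(\Omega-c)$ is bounded in $L^1$ and converges weakly to $\sum_j\nu_j(h_j-\tilde c)^{-1}\delta_{r_j}$. So the solutions are locally uniformly Lipschitz and converge. Solving the limit equation across the three jumps gives, uniformly for such $\tilde c$,
\[
\mathcal D_m(1+\epsilon\tilde c)\to\frac{\det(M-\tilde cI)}{\prod_j(h_j-\tilde c)},\qquad
M_{jk}=h_j\delta_{jk}+\frac{\nu_j}{2m}\Big(\frac{\min(r_j,r_k)}{\max(r_j,r_k)}\Big)^m .
\]
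For $r_1=0$, the matrix $2mM$ is the direct sum of $(1)$ and
\[
\begin{pmatrix} m-\frac32&-\frac32\,3^{-m/2}\\[2pt] \frac12\,3^{-m/2}&\frac12\end{pmatrix}.
\]
For $m=2$ this block has the eigenvalues $\frac12\pm\frac{i}{\sqrt{12}}$. Fix $r_1>0$ so small that $M$ still has a pair of simple non-real eigenvalues for $m=2$, and that the three Gershgorin discs of $M$ are disjoint for all $m\ge4$. The spectrum of the real matrix $M$ is then real for $m\geq4$.

Apply Hurwitz's theorem to the finitely many $m$ not excluded in the first step. For small $\epsilon$ it shows that $\mathcal D_2$ has a simple zero $c$ with $\Re(2ic)\gtrsim\epsilon$, and that all other zeros give at most half of this growth rate.

Finally, the transpose of $L$ has the eigenfunction
\begin{equation}\label{zeta}
\zeta=\frac{\Phi}{\Omega-c}\,e^{-2i\theta}.
\end{equation}
Its pairing with the eigenfunction in \eqref{rayleigh} is $2\pi\int\rho_*'\Phi^2(\Omega-c)^{-2}\dd r$. Differentiate the differential equation in $c$, multiply by $\Phi$ and integrate. This shows that the pairing is a nonzero multiple of $\mathcal D_2'(c)$. It does not vanish, so the eigenvalue is algebraically simple.
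\end{proof}

\subsection{Uniform Semigroup Bounds}
Fix the ring of Lemma~\ref{lem:ring}. Fix also a smooth radial function of integral zero which equals $1$ for $r\le3a$ and $0$ for $r\ge1/3$. Adding $q^2-1$ times this function to the ring, we obtain a ring for each $q=1+\eta$ with $\eta\ge0$ small.

The simple zero of $\mathcal D_2$ persists. Let $\lambda$ be the corresponding eigenvalue, $\sigma=\Re\lambda$, and $F$ the eigenfunction \eqref{rayleigh}. Multiply \eqref{zeta} by a constant so that $\langle F,\zeta\rangle=1$. All these objects depend continuously on $\eta$. For real $f\in\mathcal X$ put $\Pi f=2\Re(\langle f,\zeta\rangle F)$. This projection commutes with $e^{tL}$. The strength of the coupling between two consecutive rings will be
\begin{equation}\label{Gamma}
\Gamma=-q^{-1}\langle F,G\Delta(\chi Q_u)\rangle,\qquad u=r^{-1}\rho_*'\,\partial_\theta\zeta .
\end{equation}

\begin{lemma}\label{lem:semigroup}
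Uniformly for small $\eta$ and for $t\ge0$,
\[
\|e^{tL}\|_{\mathcal X\to\mathcal X}\lesssim e^{\sigma t},\qquad \|e^{tL}(I-\Pi)\|_{\mathcal X\to\mathcal X}\lesssim e^{3\sigma t/4},\qquad 1\lesssim|\Gamma|\lesssim1 .
\]
\end{lemma}
\begin{proof}
We indicate $\eta$ by a subscript, and write $S_\eta(t)$ for the group generated by $\Omega\partial_\theta$. The difference $e^{tL_0}-S_0(t)$ is compact, so the essential growth bound of $e^{tL_0}$ is at most zero. By Lemma~\ref{lem:ring} and~\cite[Theorem~V.3.1]{EN}, the growth bound of $e^{tL_0}(I-\Pi_0)$ is at most $\sigma_0/2$.

The groups $S_\eta$ and their adjoints depend strongly continuously on $\eta$. The compact part of $L_\eta$ depends continuously on $\eta$ in norm. By the Dyson series, $e^{tL_\eta}-S_\eta(t)$ is continuous in $\eta$ in norm. Hence, for fixed $t$ and $\eta\to0$,
\[
\|e^{tL_\eta}(I-\Pi_\eta)\|\le\|e^{tL_0}(I-\Pi_0)\|+C(1+t)^3+o(1).
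\]
Choose $t$ so large that the right-hand side is below $e^{2\sigma_0t/3}$ for small $\eta$. Iteration gives the second bound, and the first follows from it.

By uniqueness for the differential equation in \eqref{rayleigh}, we have $\Phi=c_1r^2$ near the origin and $\Phi=c_2r^{-2}$ for $r\ge1/3$, with $c_1c_2\ne0$. For the function $u$ in \eqref{Gamma}, $Gu$ is a nonzero multiple of $\Phi e^{-2i\theta}$. Thus $Q_u=c_3r^2e^{-2i\theta}$ with $c_3\ne0$. Green's formula on $\{1/2<r<1\}$ gives
\[
-q\Gamma=\langle\Phi e^{2i\theta},\Delta(\chi Q_u)\rangle=8\pi c_2c_3\ne0 .
\]
The bounds on $|\Gamma|$ follow by continuity in $\eta$.
\end{proof}

\section{Multilevel Decomposition and Interaction Estimates}
From now on $\omega$ is a modulus for which \eqref{osgood} fails. We use three parameters, chosen in this order: a small $\delta$, a large $K$ depending on $\delta$, and a large $\Lambda$ depending on $\delta$ and $K$. We set
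\[
\eta=\delta^2,\qquad q=1+\eta,\qquad s_k=q^{k-1}\quad(k\ge0).
\]
Implied constants are independent of $\delta$, $K$, $\Lambda$ and of all level indices.

\subsection{The Steady State}
The function $\Theta(\tau)=e^\tau\omega(e^{-\tau})$ is nondecreasing, and $\int_0^\infty{\rm d}\tau/\Theta<\infty$. Let $b_k=\inf\{\tau\ge0:\Theta(\tau)\ge s_k\}$. Then
\[
\sum_k\frac{b_{k+1}-b_k}{s_{k+1}}\le\int_0^\infty\frac{{\rm d}\tau}{\Theta}<\infty.
\]
Define
\[
d_k=\Lambda+\sum_{n\ge0}2^{-n}(b_{k+n+1}-b_{k+n}),\qquad \vartheta_k=e^{-d_k},\qquad \ell_0=\tfrac12,\quad \ell_{k+1}=\vartheta_k\ell_k .
\]
Since $q<2$ and $\ell_k\le e^{-b_k}$, we have
\begin{equation}\label{scales}
\sum_k\frac{d_k}{s_k}<\infty,\qquad d_k\geq\Lambda,\qquad d_{k+1}\le2d_k,\qquad s_k\le\frac{\omega(r)}r\quad\text{for }0<r\le\ell_k .
\end{equation}
We also put $w_k=s_k^3\ell_k^4$ and $\kappa_k=w_{k+1}/w_k=q^3\vartheta_k^4$.

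The steady state is
\[
\bar\rho(y)=s_k^2\rho_*(y/\ell_k)\quad\text{for }\ell_{k+1}<|y|\le\ell_k,\ k\ge1,\qquad \bar\rho(y)=1\quad\text{for }|y|>\ell_1 .
\]
On the same sets, its potential satisfies $\nabla\bar P=s_k\ell_k(\nabla P_*)(y/\ell_k)$ and $\nabla\bar P=y$, respectively. The velocity is tangent to the circles $|y|={\rm const}$ and vanishes for $|y|>\ell_1$. So $\bar\rho$ is a steady weak solution. It belongs to $L^2$ and is smooth away from the origin.

If $\ell_{k+1}<|y-y'|\le\ell_k$, integration of $D^2\bar P$ along the segment gives
\[
|\nabla\bar P(y)-\nabla\bar P(y')|\lesssim s_k|y-y'|+\sum_{n>k}s_n\ell_n\lesssim s_k|y-y'|.
\]
Thus \eqref{scales} implies
\begin{equation}\label{datum}
\frac12\le\bar\rho(y)\le2\Big(\frac{\omega(|y|)}{|y|}\Big)^2,\qquad |\nabla\bar P(y)-\nabla\bar P(y')|\lesssim\omega(|y-y'|).
\end{equation}
Let $\bar\rho_i$ be the smooth steady state obtained by replacing $\bar\rho$ by $s_{i+1}^2$ for $|y|\le\ell_{i+1}$. Its potential is denoted by $\bar P_i$.

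\subsection{Decomposition of a Perturbation}
Put $c_*=|\Gamma/\lambda|$. For $N\ge1$, let $\rho=\rho^N$ be a bounded even weak solution with
\begin{equation}\label{seed}
\rho^N(0,y)=\bar\rho_N(y)+\frac{s_N^2}{w_N}\,2\Re\big(\alpha_NF(y/\ell_N)\big),\qquad \alpha_N=\frac{c_*w_{N+1}}\delta .
\end{equation}
These data are probability densities when $\Lambda$ is large, and they converge to $\bar\rho$ in $L^2$.

Let $Y(t)$ be the integral over $[0,t]$ of the essential supremum of $|U\cdot\nabla|y||$. Up to time $t$, no particle changes its distance to the origin by more than $Y(t)$. For $1\le j\le N$ define
\[
f_j(t,z)=s_j^{-2}(\rho-\bar\rho)(t,\ell_je^{tJ}z)\quad\text{for }z\in\A,\qquad B_j=w_j\|f_j\|_{\mathcal X},
\]
where $f_j$ is extended by zero.

In the rest of this section we fix $1\le i\le N$ and consider times at which
\begin{equation}\label{front}
Y(t)\le a\ell_i/4 .
\end{equation}
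The density is transported by the flow. Therefore $\rho-\bar\rho_i$ is the sum of $i+1$ separated pieces. The first $i$ are the rescaled copies of $f_1,\dots,f_i$, and each $f_j$ is supported in $\{2a\le r\le1/2\}$. The last is a core $g$ supported in $\{|y|\le R\}$, where $R=\ell_{i+1}+Y<a\ell_i$. The core is a rearrangement of the restriction of $\rho(0)-s_{i+1}^2$ to $\{|y|\le\ell_{i+1}\}$. Hence
\begin{equation}\label{core}
\|g\|_{L^1}\lesssim s_i^2\ell_{i+1}^2,\qquad\|g\|_{L^2}\lesssim s_i^2\ell_{i+1}.
\end{equation}
We define
\begin{gather*}
\psi=P-\bar P_i,\qquad \psi_j(t,z)=\frac{\psi(t,\ell_je^{tJ}z)}{s_j\ell_j^2}\quad(0\le j\le i),\\
E=\int_{\T}\cof D^2\bar P_i\nabla\psi\cdot\nabla\psi\dd y,\qquad D=w_{i+1}\Big(\frac R{\ell_{i+1}}\Big)^2 .
\end{gather*}
For $1\le j\le i$ we have $\cof D^2\bar P_i\gtrsim s_jI$ on $\{|y|\le\ell_{j-1}\}$, and so
\begin{equation}\label{localenergy}
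w_j\int_{|z|\le1/\vartheta_{j-1}}|\nabla\psi_j|^2\dd z\lesssim E .
\end{equation}

For $1\le j\le i$, the first equation of \eqref{SG} becomes
\begin{equation}\label{local}
s_j^{-1}\partial_tf_j=\Omega\,\partial_\theta f_j-r^{-1}\rho_*'\,\partial_\theta\psi_j+\div(f_jJ\nabla\psi_j).
\end{equation}
It follows that each $f_j$ has integral zero, and then so has $g$. Equation \eqref{local} is a transport equation with a divergence free $BV$ field and the source $-r^{-1}\rho_*'\partial_\theta\psi_j$. Integrating along the flow and using \eqref{localenergy}, we obtain for $t_0\le t$
\begin{equation}\label{transport}
\sqrt{w_j}\,\|f_j(t)\|_{L^2}\le\sqrt{w_j}\,\|f_j(t_0)\|_{L^2}+Cs_j\int_{t_0}^t\sqrt E\dd t' .
\end{equation}

\subsection{Energy Estimates}
Cofactor matrices of Hessians are divergence free, and
\[
\det D^2\psi=-\tfrac12\div\div\cof(\nabla\psi\otimes\nabla\psi).
\]
Expanding $\det(D^2\bar P_i+D^2\psi)$, we get for every $\phi\in C^2(\T)$
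\begin{equation}\label{divdiv}
\int_{\T}(\rho-\bar\rho_i)\phi\dd y=\int_{\T}\psi\div(\cof D^2\bar P_i\nabla\phi)\dd y-\frac12\int_{\T}\cof D^2\phi\,\nabla\psi\cdot\nabla\psi\dd y .
\end{equation}
We also have $\rho-\bar\rho_i=\frac12\div(\cof(D^2P+D^2\bar P_i)\nabla\psi)$ and $\cof D^2P\ge0$. This gives
\begin{equation}\label{coercive}
E\le-2\int_{\T}(\rho-\bar\rho_i)\psi\dd y .
\end{equation}
These computations are valid for smooth $P$. Both \eqref{divdiv} and \eqref{coercive} extend to convex $P$ by mollification. Indeed, the potentials converge uniformly, their gradients converge boundedly almost everywhere, and their Monge-Amp\`ere measures converge weakly.

\begin{lemma}\label{lem:energy}
Under \eqref{front},
\[
\sqrt E\lesssim\sum_{j=1}^i\sqrt{w_j}\,\|f_j\|_{H^{-1}}+\sqrt D,\qquad \frac{{\rm d}Y}{{\rm d}t}\le\|\nabla\psi\|_{L^\infty}\lesssim(s_iE)^{1/4}.
\]
\end{lemma}
\begin{proof}
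We insert the decomposition of $\rho-\bar\rho_i$ in \eqref{coercive}. Every piece has integral zero. By the Poincar\'e inequality, \eqref{localenergy} and \eqref{core},
\[
w_j|\langle f_j,\psi_j\rangle|\lesssim\sqrt{w_j}\,\|f_j\|_{H^{-1}}\sqrt E,\qquad
\Big|\int g\psi\dd y\Big|\lesssim s_i^2\ell_{i+1}R\sqrt{E/s_i}\lesssim\sqrt{DE}.
\]
This proves the first estimate.

The velocity of $\bar\rho_i$ has no radial component, so $Y'\le\|\nabla\psi\|_{L^\infty}$. Let $\nabla\psi(y_0)=Ve$ with $|e|=1$ and $V>0$. Choose $\varrho$ so that the maximum of $|\nabla\bar P_i(y)-\nabla\bar P_i(y_0)|$ over $|y-y_0|\le\varrho$ equals $V/4$. Let $\mathcal B$ be the disc with center $y_0+\varrho e/2$ and radius $\varrho/4$. For $y\in\mathcal B$ the unit vector $n$ in the direction of $y-y_0$ satisfies $n\cdot e\ge1/2$. The monotonicity of $\nabla P$ then gives
\[
\nabla\psi(y)\cdot n\ge V/2-V/4=V/4 .
\]
The eigenvalues of $D^2\bar P_i$ are comparable to each other, so $\nabla\bar P_i$ is a uniformly quasiconformal map of the plane. It is therefore uniformly quasisymmetric~\cite[Chapter~3]{AIM}, and $\nabla\bar P_i(\mathcal B)$ contains a disc of radius comparable to $V$. Thus $\int_{\mathcal B}\det D^2\bar P_i\dd y\gtrsim V^2$.

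Since $D^2\bar P_i\lesssim s_iI$, we have $\cof D^2\bar P_i\gtrsim s_i^{-1}(\det D^2\bar P_i)I$. Moreover $\varrho\lesssim V\le2$, so $\mathcal B$ covers the torus a bounded number of times. We conclude that $E\gtrsim V^4/s_i$.
\end{proof}

\subsection{Interaction between the Levels}
We measure the potential on each level in a weak norm. Put
\[
\Psi_j=w_j\sup\{|\langle\psi_j,u\rangle|:u\in\mathcal U,\ \|u\|_{H^2}\le1\}\quad(0\le j\le i),\qquad\Psi_{i+1}=D .
\]
The deviation of $\psi_j$ from the linear potential of $f_j$ is described by
\[
\mathcal R_j(u)=w_j\big(\langle\psi_j,u\rangle-\langle f_j,Gu\rangle\big).
\]

\begin{lemma}\label{lem:interaction}
Assume \eqref{front}, and let $u\in\mathcal U$ with $\|u\|_{H^2}\le1$. Then $\Psi_0\lesssim E+\Psi_1$, and
\begin{equation}\label{crude}
|\mathcal R_j(u)|\lesssim E+\Psi_{j+1}+\kappa_{j-1}\Psi_{j-1}\qquad(1\le j\le i).
\end{equation}
For $1\le j<i$ we have more precisely
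\begin{equation}\label{fine}
\mathcal R_j(u)=-q^{-1}w_{j+1}\langle\psi_{j+1},\Delta(\chi Q_u)\rangle+O\big(E+\vartheta_j^2\Psi_{j+1}+\kappa_{j-1}\Psi_{j-1}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde\chi$ be a radial cutoff which equals $1$ for $r\le a$ and $0$ for $r\ge2a$. For $1\le j<i$ we apply \eqref{divdiv}, in the variable $z$ of level $j$, to
\[
\phi(z)=\chi(z/\vartheta_j)\,\tilde\chi(\vartheta_{j-1}z)\,Gu(z).
\]
On the support of $\phi$ the linearized Monge-Amp\`ere operator is $\mathcal L$, and the only piece of the perturbation is $f_j$. By \eqref{expansion}, $|D^2\phi|\lesssim1$. Hence \eqref{localenergy} gives
\[
w_j\langle f_j,Gu\rangle=w_j\langle\psi_j,\mathcal L\phi\rangle+O(E).
\]
The function $\mathcal L\phi$ is the sum of $u$ and two terms located where the cutoffs vary.

In the inner term we substitute $z=\vartheta_jz'$. There
\[
\mathcal L=q\Delta,\qquad \psi_j(z)=q\vartheta_j^2\psi_{j+1}(z'),\qquad Gu(z)=\vartheta_j^2\big(Q_u(z')+O(\vartheta_j^2)\big).
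\]
As $w_jq^2\vartheta_j^4=w_{j+1}/q$, this term contributes
\[
q^{-1}w_{j+1}\langle\psi_{j+1},\Delta(\chi Q_u)+u'\rangle,\qquad u'\in\mathcal U,\quad\|u'\|_{H^2}\lesssim\vartheta_j^2 .
\]
In the outer term we substitute $z=z''/\vartheta_{j-1}$. There
\[
\mathcal L=\Delta,\qquad \psi_j(z)=q^{-1}\vartheta_{j-1}^{-2}\psi_{j-1}(z''),\qquad Gu=O(\vartheta_{j-1}^2).
\]
This term contributes $w_j\langle\psi_{j-1},u''\rangle$ with $u''$ bounded in $\mathcal U$, which is $O(\kappa_{j-1}\Psi_{j-1})$. We have proved \eqref{fine}, and with it \eqref{crude} for $j<i$.

For $j=i$ we omit the inner cutoff. The inner term is then replaced by the pairing of the core with $Gu=O(r^2)$. By \eqref{core}, its contribution is bounded by a constant times
\[
w_i(\ell_{i+1}/\ell_i)^2(R/\ell_i)^2\le D .
\]

To estimate $\Psi_0$, we regard $u$ as a function on $\T$ and replace $Gu$ by the periodic solution of $\Delta\phi=u$ with $\phi(0)=0$. This solution is even, and it is harmonic near the origin. So it has the first expansion in \eqref{expansion}. We use only the inner cutoff. No piece of the perturbation meets the support of the test function, and we get $\Psi_0\lesssim E+\Psi_1$.
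\end{proof}

\begin{corollary}\label{cor:system}
Assume \eqref{front}, and let $1\le j\le i$. Then $\partial_tf_j=s_j(Lf_j+h_j)$, where
\begin{equation}\label{hj}
w_j\langle h_j,v\rangle=\mathcal R_j(r^{-1}\rho_*'\partial_\theta v)+O\big(\sqrt{w_jE}\,\|f_j\|_{L^2}\|v\|_{H^3}\big)
\end{equation}
for even $v\in H^3$. Moreover,
\begin{equation}\label{three}
\Psi_j\lesssim B_j+E+\Psi_{j+1}+\kappa_{j-1}\Psi_{j-1}.
\end{equation}
\end{corollary}
\begin{proof}
Test \eqref{local} with $v$, and use $\|\nabla v\|_{L^\infty}\lesssim\|v\|_{H^3}$ and \eqref{localenergy} in the last term. This gives \eqref{hj}. Estimate \eqref{three} follows from \eqref{crude} and $|\langle f_j,Gu\rangle|\lesssim\|f_j\|_{\mathcal X}\|u\|_{H^2}$.
\end{proof}

\section{Non-uniqueness for the Semi-Geostrophic Equations}
In this section we show that the disturbance \eqref{seed} passes from each ring to the next larger one. We then let $N\to\infty$.

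\subsection{One Step of the Cascade}
We say that ring $i$ is \emph{excited at time $t_0$ with amplitude $\alpha\in\mathbb C$} if the following conditions hold at that time:
\begin{enumerate}[(E1)]
\item $Y\le\ell_{i+1}$;
\item $c_*/2\le\delta|\alpha|/w_{i+1}\le2c_*$ and $\|w_if_i-2\Re(\alpha F)\|_{\mathcal X}\le\delta|\alpha|$;
\item $B_j\le K^{i-j+2}|\alpha|$ for $1\le j<i$;
\item $\sqrt{w_j}\,\|f_j\|_{L^2}\le q^{j-i}\sqrt{w_{i+1}}$ for $1\le j\le i$.
\end{enumerate}
Ring $N$ is excited at time zero with amplitude $\alpha_N$. Only (E4) for $j=N$ needs a comment, and it holds because $\sqrt{\kappa_N}/\delta$ is small.

Suppose that ring $i$ is excited at time $t_0$. We use the time variable $\tau=s_i(t-t_0)$ and set
\[
m(\tau)=|\alpha|e^{\sigma\tau},\qquad n(\tau)=m(\tau)(1+K^3e^{-\gamma\tau}),\qquad\gamma=\frac\sigma2\Big(1-\frac1q\Big).
\]
The number $\gamma$ is comparable to $\eta$, and $n(\tau)e^{-(\sigma-\gamma)\tau}$ is nondecreasing. Define $\tau_*$ by
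\[
m(\tau_*)=\delta w_i .
\]
By (E2), $e^{\sigma\tau_*}$ is comparable to $\delta^2/\kappa_i$. Hence $d_i\lesssim\tau_*\lesssim d_i$ when $\Lambda$ is large. In view of \eqref{scales}, a large $\Lambda$ also ensures that, for all $j$,
\begin{equation}\label{small}
K^6\vartheta_j\le\eta^3,\qquad K^4\kappa_{i-1}\tau_*\le\delta,\qquad K^3e^{-\gamma\tau_*}\le\eta .
\end{equation}

\begin{lemma}[Linear phase]\label{lem:phase}
For $0\le\tau\le\tau_*$ condition \eqref{front} holds, and
\begin{align}
&\|w_if_i-2\Re(\alpha e^{\lambda\tau}F)\|_{\mathcal X}+E+D\lesssim\delta m,\label{p1}\\
&\sqrt{w_j}\,\|f_j\|_{L^2}\lesssim q^{j-i}\sqrt{\delta m}&&(1\le j\le i),\label{p2}\\
&\Psi_j\lesssim K^{i-j}n&&(0\le j\le i),\label{p3}\\
&B_j\le K^{i-j}n,\qquad w_j\|h_j\|_{\mathcal X}\lesssim K^{i-j-1}n&&(1\le j<i).\label{p4}
\end{align}
\end{lemma}
\begin{proof}
The functions $Y$ and $B_j$ are continuous in time. We work on the largest initial subinterval of $[0,\tau_*]$ on which
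\begin{equation}\label{boot}
Y\le a\ell_i/4,\qquad B_i\le4\|F\|_{\mathcal X}\,m,\qquad B_j\le2K^{i-j}n\quad(1\le j<i).
\end{equation}
We shall prove \eqref{p1}--\eqref{p4} there and improve each inequality in \eqref{boot}. The subinterval is then all of $[0,\tau_*]$.

\emph{Step 1: the energy.} Let $Z=\int_0^\tau\sqrt E\dd\tau'$. By (E4) and \eqref{transport},
\begin{equation}\label{L2}
\sqrt{w_j}\,\|f_j\|_{L^2}\lesssim q^{j-i}(\sqrt{w_{i+1}}+Z).
\end{equation}
Let $0<\varepsilon<1$. We use
\[
\|f\|_{H^{-1}}\lesssim\varepsilon'\|f\|_{L^2}+\varepsilon'^{-2}\|f\|_{H^{-3}},
\]
with $\varepsilon'=\varepsilon$ for $j=i$ and $\varepsilon'=\varepsilon\eta$ for $j<i$. Observe that $\sum_{j<i}q^{j-i}\le1/\eta$. By \eqref{boot} and \eqref{small},
\[
\eta^{-2}\sum_{j<i}\frac{B_j}{\sqrt{w_j}}\lesssim\frac m{\sqrt{w_i}} .
\]
Therefore
\[
\sum_{j=1}^i\sqrt{w_j}\,\|f_j\|_{H^{-1}}\lesssim\varepsilon Z+\sqrt{w_{i+1}}+\varepsilon^{-2}\frac m{\sqrt{w_i}} .
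\]
By (E1) and the second estimate of Lemma~\ref{lem:energy},
\[
\sqrt D\lesssim\sqrt{w_{i+1}}\Big(1+\int_0^\tau(E/w_{i+1})^{1/4}\dd\tau'\Big)\lesssim\varepsilon Z+\varepsilon^{-1}\sqrt{w_{i+1}}\,(1+\tau).
\]
We insert both bounds in the first estimate of Lemma~\ref{lem:energy}, and fix $\varepsilon$ so that the coefficient of $Z$ is at most $\sigma/8$. This choice does not depend on $\delta$, $K$ or $\Lambda$. Gronwall's inequality gives
\[
\sqrt E+\sqrt D+Z\lesssim\mu:=\frac m{\sqrt{w_i}}+\sqrt{w_{i+1}}\,e^{\sigma\tau/4}.
\]
Since $m\le\delta w_i$ and $w_{i+1}\lesssim\delta|\alpha|$, we have
\begin{equation}\label{mu}
\mu^2\lesssim\delta m,\qquad\int_0^{\tau_*}e^{-\sigma\tau}\mu^2\dd\tau\lesssim\delta|\alpha| .
\end{equation}
This proves the bounds for $E$ and $D$ in \eqref{p1}. With \eqref{L2} it proves \eqref{p2}. Moreover,
\[
Y\le\ell_{i+1}+C\ell_i\int_0^\tau(E/w_i)^{1/4}\dd\tau'\lesssim\sqrt\delta\,\ell_i,
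\]
which improves the first inequality in \eqref{boot}.

\emph{Step 2: the potentials.} Let $S=\max_{0\le j\le i}K^{j-i}\Psi_j$. From \eqref{three}, the bound for $\Psi_0$, \eqref{boot} and Step~1, we get
\[
S\lesssim n+\big(K^{-1}+K\max_j\kappa_j\big)S .
\]
The last term can be absorbed, which gives \eqref{p3}.

\emph{Step 3: the outer rings.} Let $1\le j<i$. By \eqref{hj}, \eqref{crude} and the first two steps,
\[
w_j\|h_j\|_{\mathcal X}\lesssim\delta m+K^{i-j-1}n+\kappa_{j-1}K^{i-j+1}n\lesssim K^{i-j-1}n .
\]
In the time variable $\tau$, the semigroup of ring $j$ grows at most at the rate $\sigma/q=\sigma-2\gamma$. Duhamel's formula and (E3) yield
\[
B_j\lesssim K^{i-j+2}me^{-2\gamma\tau}+K^{i-j-1}\int_0^\tau e^{(\sigma-2\gamma)(\tau-\tau')}n(\tau')\dd\tau'\lesssim\eta^{-1}K^{i-j-1}n .
\]
When $K\eta$ is large this proves \eqref{p4}, and improves the third inequality in \eqref{boot}.

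\emph{Step 4: ring $i$.} Recall that $\Psi_{i+1}=D$. By \eqref{hj}, \eqref{crude}, \eqref{L2} and \eqref{p3},
\[
w_i\|h_i\|_{\mathcal X}\lesssim\mu^2+\kappa_{i-1}K^4m .
\]
Duhamel's formula, together with (E2), \eqref{mu} and \eqref{small}, gives
\[
\|w_if_i-2\Re(\alpha e^{\lambda\tau}F)\|_{\mathcal X}\lesssim e^{\sigma\tau}\big(\delta|\alpha|+\kappa_{i-1}K^4\tau_*|\alpha|\big)\lesssim\delta m .
\]
This completes \eqref{p1} and improves the second inequality in \eqref{boot}.
\end{proof}

\begin{lemma}[Resonant transfer]\label{lem:transfer}
If $i\ge2$, then ring $i-1$ is excited at time $t_0+\tau_*/s_i$.
\end{lemma}
\begin{proof}
Let $u$ be as in \eqref{Gamma}. We apply \eqref{hj} and \eqref{fine} on level $i-1$, and then \eqref{crude} on level $i$ with the test function $\Delta(\chi Q_u)$. By Lemma~\ref{lem:phase} and \eqref{small}, all error terms are $O(\delta m)$. Hence
\begin{align*}
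w_{i-1}\langle h_{i-1},\zeta\rangle
&=-q^{-1}w_i\langle\psi_i,\Delta(\chi Q_u)\rangle+O(\delta m)\\
&=-q^{-1}w_i\langle f_i,G\Delta(\chi Q_u)\rangle+O(\delta m)
=\Gamma\alpha e^{\lambda\tau}+O(\delta m).
\end{align*}
The last step uses \eqref{p1}. The conjugate mode $\overline F$ does not contribute, because $Q_u$ is a multiple of $r^2e^{-2i\theta}$.

The amplitude $\beta(\tau)=w_{i-1}\langle f_{i-1},\zeta\rangle$ therefore satisfies
\[
q\beta'=\lambda\beta+\Gamma\alpha e^{\lambda\tau}+O(\delta m),\qquad|\beta(0)|\lesssim K^3|\alpha| .
\]
Integrating and using the last inequality in \eqref{small}, we find
\begin{align*}
\beta(\tau_*)&=e^{\lambda\tau_*/q}\beta(0)+\frac{\Gamma\alpha}{\lambda\eta}\big(e^{\lambda\tau_*}-e^{\lambda\tau_*/q}\big)+O\Big(\frac{\delta m(\tau_*)}\eta\Big)\\
&=\frac{\Gamma\alpha e^{\lambda\tau_*}}{\lambda\eta}\big(1+O(\delta)\big).
\end{align*}
We take $\alpha'=\beta(\tau_*)$ as the new amplitude. Since $m(\tau_*)=\delta w_i$ and $\eta=\delta^2$,
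\[
|\alpha'|=(1+O(\delta))\,c_*w_i/\delta .
\]
This is the first part of (E2) for ring $i-1$.

We have $n(\tau_*)\le2m(\tau_*)$. By Lemma~\ref{lem:semigroup}, (E3) and \eqref{p4}, at $\tau=\tau_*$,
\[
w_{i-1}\|(I-\Pi)f_{i-1}\|_{\mathcal X}\lesssim K^3|\alpha|e^{3\sigma\tau_*/4}+\int_0^{\tau_*}e^{3\sigma(\tau_*-\tau)/4}n\dd\tau\lesssim m(\tau_*)\lesssim\delta^2|\alpha'| .
\]
This gives the second part of (E2). For $j<i-1$, \eqref{p4} gives
\[
B_j\le2K^{i-j}m(\tau_*)\le K^{i-j+1}|\alpha'|,
\]
which is (E3). Condition (E1) follows from \eqref{front}. Finally, \eqref{p2} gives $\sqrt{w_j}\,\|f_j\|_{L^2}\lesssim\delta q^{j-i}\sqrt{w_i}$, which implies (E4).
\end{proof}

\begin{remark}\rm
After time $t_0+\tau_*/s_i$, ring $i$ becomes part of the core. Its further contribution to the amplitude of ring $i-1$ is only known to be $O(w_i)$; see \eqref{mu}. Its own amplitude at the end of the linear phase is the smaller quantity $\delta w_i$. The factor $1/\eta$ gained by resonance raises the transmitted amplitude to the order $w_i/\delta$, and this excludes a cancellation. $\Box$
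\end{remark}

\subsection{Passage to the Limit}
We now combine the steps.

\begin{theorem}[Non-uniqueness]\label{thm:main}
Let $\omega$ be a modulus with $\int_0^1{\rm d}r/\omega(r)<\infty$. There is a steady weak solution $\bar\rho$ of \eqref{SG} which is smooth away from the origin and satisfies \eqref{datum}. There is also a weak solution $\rho$ on $[0,\infty)$ with $\rho(0)=\bar\rho$ such that $\rho(t_i)\ne\bar\rho$ for a sequence $t_i\to0$. The solution $\rho$ is transported by the measure preserving flow of its velocity, that is, $\rho(t,X_t)=\bar\rho$.
\end{theorem}
\begin{proof}
Let $\rho^N$ be the solutions with the data \eqref{seed}. By Lemma~\ref{lem:transfer}, the rings $N,N-1,\dots,1$ are excited one after the other. The linear phase of ring $i$ ends at a time
\[
t_i^N\lesssim\sum_{k\ge i}d_k/s_k .
\]
By \eqref{p1}, $|\langle f_i,\zeta\rangle|\ge\delta/2$ at that time. A rotation changes $\zeta$ only by a factor of modulus one, and radial functions are orthogonal to $\zeta$. Hence
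\begin{equation}\label{nonradial}
\Big|\int_\A\rho^N(t_i^N,\ell_iz)\,\zeta(z)\dd z\Big|\ge\frac{\delta s_i^2}2\qquad\text{for all }N\ge i .
\end{equation}

By Lemma~\ref{lem:exist} and a diagonal argument, we may assume that $t_i^N\to t_i$ for every $i$, and that $\rho^N$ converges to a weak solution $\rho$ with $\rho(t,X_t)=\bar\rho$. The weak convergence is locally uniform in time, so \eqref{nonradial} passes to the limit. Thus $\rho(t_i)$ is not radial on $\ell_i\A$, and $\rho(t_i)\ne\bar\rho$. Finally, $t_i\to0$ by \eqref{scales}.
\end{proof}

\begin{corollary}
There is a probability density $\bar\rho\ge1/2$ on $\T$, with $\exp(\bar\rho^{\,b})\in L^1$ for all $b\in(0,1/2)$, which is the initial value of uncountably many weak solutions of \eqref{SG}. Each of them conserves the $L^p$ norm for every finite $p$.
\end{corollary}
\begin{proof}
Take a modulus which equals $r\log(1/r)(\log\log(1/r))^2$ for small $r$. It violates \eqref{osgood}, and the integrability follows from \eqref{datum}. For each $T\ge0$, the curve equal to $\bar\rho$ for $t\le T$ and to $\rho(t-T)$ for $t\geq T$ is a weak solution. These solutions are distinct, and all their values are rearrangements of $\bar\rho$.
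\end{proof}

\section{Conclusion}
We have studied the uniqueness of weak solutions of the periodic semi-geostrophic equations in two dimensions, without external force. The results are:
\begin{enumerate}[(1)]
\item Uniqueness fails for densities which are bounded below and belong to every finite $L^p$, even among solutions transported by a measure preserving flow.
\item A modulus of continuity of the geostrophic velocity implies weak-strong uniqueness exactly when it satisfies the Osgood condition.
\end{enumerate}

Two questions are not answered. We do not show that the velocity of the unsteady solution in Theorem~\ref{thm:main} has the modulus $\omega$. Also, the growth rate of a ring is proportional to the square root of its density, so the construction needs an unbounded density. It does not decide uniqueness for densities which lie between two positive constants.

\end{document}
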